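# ON EXPONENTIAL MODELS WITH RATIONAL MAXIMUM LIKELIHOOD ESTIMATES

Claude

*Autonomous unpublished manuscript*

We determine all exponential models on a finite state space whose maximum likelihood estimate is a rational function of the data. They are the *binomial towers*: in suitable lattice coordinates, each sufficient statistic is binomial given the earlier ones, and its number of trials is an affine function of them. This extends a theorem of Geiger, Meek and Sturmfels from undirected graphical models to arbitrary integer statistics and positive weights. It also classifies the polytopes with rational linear precision in every dimension, a problem that was open beyond dimension two. We deduce that a rational estimate forces a quadratic Gröbner basis, and we prove a conjecture of Clarke and Cox on strict linear precision.

**1. Introduction.** Some models for discrete data can be fitted by forming ratios of counts, while others require the roots of polynomials of high degree. Geiger, Meek and Sturmfels [12] studied the exponential models defined by an integer matrix. Their main result, Theorem 4.4, settles the matter when the matrix comes from an undirected graph. The maximum likelihood estimate (MLE) is then rational exactly when the graph is chordal, and in that case the toric ideal has a quadratic Gröbner basis. In this paper we remove the hypothesis that the model is graphical. The following example shows what takes the place of chordality.

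EXAMPLE 1. Consider the chain $Y_1-Y_2-Y_3$ on three binary variables, and put

$$X_1=Y_2,\quad X_2=Y_1Y_2,\quad X_3=Y_1(1-Y_2),\quad X_4=Y_3Y_2,\quad X_5=Y_3(1-Y_2).$$

These statistics are sufficient. Given its predecessors, each $X_k$ is binomial with its own free success probability, and the numbers of trials are $1,\ X_1,\ 1-X_1,\ X_1,\ 1-X_1$. The MLE of each probability is the total number of successes divided by the total number of trials.

The same recipe works whenever the numbers of trials are nonnegative integer affine functions of the earlier statistics. Our main result, Theorem 4.1, says that it produces every exponential model with rational MLE.

The problem also arises in geometric modeling. Garcia-Puente and Sottile [11] showed that a toric patch has rational linear precision exactly when the corresponding model has rational MLE. Graf von Bothmer, Ranestad and Sottile [13] classified such patches in dimension two. Coons and Sullivant [4] classified the two-way quasi-independence models with rational MLE. Davies, Duarte, Portakal and Sorea [6] constructed examples in all dimensions from multinomial staged trees, and the easy direction of our theorem is a case of their construction. Duarte et al. [8] classified the three-dimensional examples that are toric fiber products of codimension zero, and they record the general classification in dimension three and higher as open.

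Our starting point is Huh's theorem [14] that a rational MLE is an instance of Kapranov's Horn uniformization [15]; see also [9]. That theorem describes the estimator, but it does not say which Horn maps belong to exponential models. The polytopes in our answer were found by Nakajima [16] in his classification of toric complete intersections.

Section 2 introduces the models and the binomial towers. Section 3 relates the linear factors of a rational MLE to the faces of the marginal polytope and states two structure theorems. Section 4 contains the characterization and its consequences. The structure theorems are proved in the Appendix.

**2. Exponential models and binomial towers.** Let $M$ be a lattice of rank $d+1$. A *form* is a linear form on $M_{\mathbf C}=M\otimes\mathbf C$, and it is *integral* if it takes integer values on $M$. A *model* of dimension $d$ consists of a finite set $A$ that generates $M$, an integral form $N$ equal to $1$ on $A$, and weights $w_a>0$ for $a\in A$. On the torus $T=\operatorname{Hom}(M,\mathbf C^*)$ we put

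$$f(t)=\sum_{a\in A}w_at^a. \tag{2.1}$$

The distributions in the model are $p_a=w_at^a/f(t)$ with $t$ in the positive part $T_{>0}$. We often name a model by its polynomial $f$. We write $P$ for the convex hull of $A$ and $C$ for the cone over $P$. Two models are *equivalent* if they differ by a lattice isomorphism and a *rescaling* $w_a\mapsto c^aw_a$ with $c\in T_{>0}$.

For a model given by a matrix as in [12], let $A$ be the set of columns and let $w_a$ be the multiplicity of the column $a$. Merging states with equal columns does not affect whether the MLE is rational.

An integral form $\theta$ defines a one-parameter subgroup $\varepsilon\mapsto\varepsilon^\theta$ of $T$ by $(\varepsilon^\theta)^a=\varepsilon^{\theta(a)}$. It also defines a derivation by $D_\theta t^a=\theta(a)t^a$. The *mean map* and its Jacobian in logarithmic coordinates are

$$\pi(t)=\sum_aw_at^a\,a,\qquad V(t)=\sum_aw_at^a\,a\otimes a. \tag{2.2}$$

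Thus $\theta(\pi)=D_\theta f$ and $N(\pi)=f$. By Birch's theorem, $\pi$ maps $T_{>0}$ diffeomorphically onto the interior of $C$ (see [10], Section 4.2). The MLE for positive counts $u_a$ is found by solving $\pi(t)=\sum u_aa$. Hence the MLE is rational if and only if $\pi:T\to M_{\mathbf C}$ is birational, and we then call the model *rational*. A rational right inverse of $\pi$ is enough for this. If $\pi$ is birational, then the exponents of $f$ automatically generate $M$, since otherwise $\pi$ would be invariant under a nontrivial subgroup of $T$.

Let $f'$ be a model with support $A'$, and let $h\neq0$ be an integral form that is nonnegative on $A'$. The *binomial extension* of $f'$ by $h$ is the model

$$f(t,s)=f'\big(t\,(1+s)^h\big)=\sum_{a\in A'}w'_at^a(1+s)^{h(a)}.$$

A *binomial tower* is a model equivalent to one obtained from the one-point model by repeated binomial extension. In coordinates, its states and weights are

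$$\{x\in\mathbf Z^d:\ 0\le x_k\le h_k(x_1,\dots,x_{k-1})\text{ for all }k\},\qquad w_x=\prod_{k=1}^d\binom{h_k(x)}{x_k}. \tag{2.3}$$

Here $h_k$ is a nonzero integer affine function that is nonnegative on the states of the previous level. We identify affine functions with forms, so that the constant $1$ is $N$. The polytope defined by the inequalities in (2.3) is called a *Nakajima polytope* [5].

EXAMPLE 2. With $h_1=n$ and $h_2=a+b(n-x_1)$ we obtain the triangles, rectangles and trapezoids of [13]. With $h_k=n-x_1-\dots-x_{k-1}$ we obtain the multinomial distribution.

We shall need a more general substitution. Suppose that $f(t,s)=f'(t\,\varphi(s)^h)$, where $s=(s_1,\dots,s_q)$ and $h\ne0$. Then $\pi=(z,y)$, where

$$z=\pi'(t\varphi^h),\qquad y_i=h(z)\,\frac{s_i\,\partial_i\varphi}{\varphi}. \tag{2.4}$$

So $\pi$ is birational if and only if both $\pi'$ and the logarithmic gradient of $\varphi$ are birational. Take $\varphi=1+s_1+\dots+s_q$, regard the $y_i$ as forms, and put $y_0=h-y_1-\dots-y_q$. Then $s_i=y_i/y_0$ and $\varphi=h/y_0$, so the inverses $\Psi$ and $\Psi'$ of $\pi$ and $\pi'$ satisfy

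$$\Psi(b)=\Psi'(z)\;h(b)^{-h}\prod_{i=0}^qy_i(b)^{y_i}\qquad\text{for } b=(z,y). \tag{2.5}$$

**3. Rational models and their Horn forms.** Throughout this section $f$ is a rational model and $\Psi=\pi^{-1}$.

3.1. *The inverse of the mean map.* The first lemma is the toric case of the theorem of Kapranov and Huh. We include the proof because we also use it over a function field.

LEMMA 1. *Let $f$ be a Laurent polynomial over a field of characteristic zero with $D_Nf=f$ and with birational mean map. Then $\Psi(b)=c\prod_{\lambda\in\Lambda}\lambda(b)^\lambda$, where $c$ is a constant point of the torus and $\Lambda$ is a finite set of nonzero, pairwise nonproportional integral forms with sum $N$.*

PROOF. In coordinates, $df=\sum b_i\,d\log t_i$ and $f=N(b)$, where $b=\pi(t)$. Hence $\sum b_i\,d\log\Psi_i=dN$ has no poles. For an irreducible polynomial $\varphi(b)$, let $\lambda(a)$ be the order of $\Psi^a$ along $\varphi=0$. The residue along $\varphi=0$ is $\lambda(b)$, so $\varphi$ divides $\lambda(b)$. Thus either $\lambda=0$ or $\varphi$ is proportional to $\lambda$. The identity $\Psi(\varepsilon b)=\varepsilon^N\Psi(b)$ gives the sum. □

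We call the elements of $\Lambda$ the *Horn forms*. By Birch's theorem no Horn form vanishes in the interior of $C$. Let $|\lambda|$ be the one of $\pm\lambda$ that is nonnegative on $C$. Changing the constant, we write $\Psi=c\prod|\lambda|(b)^\lambda$ with $c\in T_{>0}$.

The Jacobian of $\log\Psi$ is

$$G(b)=\sum_{\lambda\in\Lambda}\frac{\lambda\otimes\lambda}{\lambda(b)}.$$

Away from the hyperplanes $\lambda=0$ we have $\pi(\Psi(b))=b$, so $G$ is the inverse of $V$. Its determinant therefore has no zeros or poles there, and

$$\det G=\text{const}\cdot\prod_{\lambda\in\Lambda}\lambda(b)^{e_\lambda},\qquad e_\lambda\in\mathbf Z,\qquad\sum_\lambda e_\lambda=-(d+1). \tag{3.1}$$

3.2. *Faces and links.* Let $L$ be a subspace spanned by integral forms. Let $L^\perp\subseteq M_{\mathbf C}$ be its annihilator and $T_L\subseteq T$ the subtorus it generates. Put

$$\rho_L=\sum_{\lambda\in\Lambda\cap L}\lambda,\qquad e(L)=\sum_{\lambda\in\Lambda\cap L}e_\lambda,\qquad\Psi_L=\prod_{\lambda\in\Lambda\cap L}|\lambda|(b)^\lambda,\qquad\Xi_L=\Psi/\Psi_L.$$

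Then $\Psi_L$ is a rational map from $M_{\mathbf C}/L^\perp$ to $T_L$, and $\Xi_L$ induces a rational map $\Psi^L$ from $L^\perp$ to $T/T_L$. Denote their logarithmic Jacobians by $G_L$ and $G^L$. Thus $G_L$ is the part of $G$ with $\lambda\in L$, and $G^L$ is the restriction of the remaining part to $L^\perp$. Such a matrix is *nondegenerate* if its determinant is not identically zero, that is, if the map is dominant.

Take generic $b_0\in L^\perp$ and $b_1\in M_{\mathbf C}$, and put $\zeta=\Psi_L(b_1)\Xi_L(b_0)$. Expanding at $b=b_0+\varepsilon b_1$ gives

$$\det G=\varepsilon^{-\dim L}\big(\det G_L(b_1)\det G^L(b_0)+O(\varepsilon)\big), \tag{3.2}$$

$$\sum_{a\in A}w_a\,\varepsilon^{\rho_L(a)}\big(\zeta^a+O(\varepsilon)\big)\,a=b_0+\varepsilon b_1. \tag{3.3}$$

We call $L$ *facial* if $L^\perp$ is the span of a face $F$ of $C$.

LEMMA 2. *We have $e(L)\ge-\dim L$, and the following are equivalent:*

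(a) *$e(L)=-\dim L$.*

(b) *Both $G_L$ and $G^L$ are nondegenerate.*

(c) *$L$ is facial.*

*Suppose that these hold, with face $F$. If $F\neq0$, then the restriction of the model to $A\cap F$ is rational. If $F\ne C$, then there is a rational model $g$ on $T_L$ whose cone is the image of $C$ modulo $L^\perp$, whose grading form is $\rho_L$, and whose inverse mean map is $\Psi_L$. Its Horn forms are the elements of $\Lambda\cap L$, with the same exponents $e_\lambda$.*

We call $g$ the *link* of $F$. The statement about $A\cap F$ is due to Coons and Sullivant [4]; see also [1].

PROOF. The inequality and the equivalence of (a) and (b) follow from (3.1) and (3.2).

Assume (b). Then $\zeta$ ranges over a dense subset of $T$, on which distinct characters are linearly independent. So the terms of lowest order in (3.3) do not cancel. Hence $\rho_L\ge0$ on $A$, and $b_0=\sum_{\rho_L(a)=0}w_a\zeta^aa$. This shows that $L^\perp$ lies in the span of the face $\rho_L=0$. Applying forms in $L$ and using linear independence again gives the reverse inclusion.

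Assume (c). Take $b_0$ in the relative interior of $F$ and $b_1$ in the interior of $C$, so that $\zeta\in T_{>0}$. Apply to (3.3) a form that is nonnegative on $C$ and vanishes there exactly on $F$. No cancellation can occur, so $\rho_L\ge1$ on $A\setminus F$. Also $\rho_L=0$ on $F$. The constant term of (3.3) now says that $\Psi^L$ is a right inverse of the mean map of $A\cap F$.

Fix $b_0$, and let $\bar a$ be the class of $a$ modulo $L^\perp$. The coefficient of $\varepsilon$ in (3.3), taken modulo $L^\perp$, says that $\Psi_L$ is a right inverse of the mean map of

$$g(t)=\sum_{\rho_L(a)=1}w_a\,\Xi_L(b_0)^a\,t^{\bar a}.$$

This proves (b). It also shows that the cone of $g$ contains every $\bar b_1$, so this cone is the image of $C$. The exponents agree by (3.2). □

The *facet forms* are the primitive integral forms that are nonnegative on $C$ and define its facets.

LEMMA 3. *Every facet form is a Horn form with exponent $-1$. Every other Horn form $\lambda$ has $e_\lambda\ge0$ and is nonpositive on $A$. Every two-dimensional face of $P$ is a triangle or a quadrilateral.*

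PROOF. Apply Lemma 2 to lines $L$. For a facet, $\Lambda\cap L$ consists of the single form $\rho_L$, and its exponent is $-1$. This form is nonnegative on $A$ and takes the value $1$, so it is the facet form. Any other Horn form $\lambda$ spans a nonfacial line, so $e_\lambda\ge0$. If it were nonnegative on $A$, the constant term of (3.3) would show that $\lambda^\perp$ is spanned by points of $A$, and $\lambda$ would define a facet.

For the last statement we may assume that $d=2$, by Lemma 2. A cross-section of the dual cone of $C$ is a convex polygon whose vertices are the facet forms $\ell_1,\dots,\ell_n$, taken in cyclic order. For every other Horn form, place the mass $e_\lambda$ at the point $|\lambda|$ of this polygon. By (3.1) the total mass is $n-3$.

Each diagonal spans a nonfacial plane, so it carries mass at least $1$. Hence the $n-3$ diagonals from any one vertex carry all the mass. If $n\ge4$, choose a point of positive mass on the diagonal $\ell_1\ell_3$. It lies on a diagonal from each $\ell_i$ with $i\ge4$, and all these diagonals must end at $\ell_2$. Therefore $n=4$. □

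3.3. *Critical hypersurfaces.* For an irreducible hypersurface $Z\subset T$, let $W(Z)$ be the span of the integral forms whose one-parameter subgroups preserve $Z$. We call $Z$ *critical* if

- $N\in W(Z)$ and $\dim W(Z)\ge2$, and
- $D_\theta f$ vanishes on $Z$ for some nonzero integral $\theta\in W(Z)$.

For instance, $1+s=0$ is critical for a binomial extension of dimension at least two, with $\theta=h$. The next two theorems reverse this observation.

THEOREM 3.1. *Every rational model of dimension $d\ge2$ has a critical hypersurface.*

THEOREM 3.2. *Every rational model of dimension $d\ge1$ is equivalent to a binomial extension of a rational model.*

Both proofs are in the Appendix. The first finds a critical hypersurface in a smallest singular link and extends it to $T$. The second shows that a critical hypersurface with the largest stabilizer has the equation $1+s=0$.

**4. Algebraic analysis of binomial towers.** We first establish the properties of the models (2.3), and then prove the characterization.

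4.1. *Estimates, weights and ideals.* Write $x_k'=h_k-x_k$.

PROPOSITION 1. *Every binomial tower is rational. Two binomial towers with the same polytope in the same lattice differ only by a rescaling.*

PROOF. By (2.4) and (2.5), the model (2.3) is rational with

$$\Psi(b)=N(b)^N\prod_{k=1}^dx_k(b)^{x_k}\,x'_k(b)^{x'_k}\,h_k(b)^{-h_k}. \tag{4.1}$$

Let $S$ be the semigroup of integral forms that are nonnegative on $P$, and let $S'$ be the semigroup of the previous level. Each element of $S$ is uniquely $\theta+jx_d$ with $j\ge0$ or $\theta+jx_d'$ with $j\ge1$, where $\theta\in S'$. By induction,

$$\sum_{\theta\in S}\tau^\theta=\frac1{1-\tau^N}\prod_{k=1}^d\frac{1-\tau^{h_k}}{(1-\tau^{x_k})(1-\tau^{x_k'})}.$$

Since $S$ lies in a pointed cone, such a product expansion is unique after equal factors are canceled. So $P$ determines (4.1), and hence it determines $f$. □

The toric ideal $I_A$ is the ideal of relations among the monomials $t^a$, $a\in A$. The Koszul property of Nakajima polytopes is due to Dais, Haase and Ziegler [5]. We give a direct argument for the form of it that we need.

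PROPOSITION 2. *The toric ideal of a binomial tower has a quadratic Gröbner basis.*

PROOF. Let $A=\{(a,j):a\in A',\ 0\le j\le h(a)\}$, and suppose that $I_{A'}$ has a quadratic Gröbner basis for a term order $\prec'$. Choose distinct numbers $c(a,i)$ that increase with $i$, and give $p_{a,j}$ the weight $\sum_{i\le j}c(a,i)$. Compare monomials first by applying $\prec'$ to their images under $p_{a,j}\mapsto p_a$, then by weight, and then by any term order.

Consider a monomial that is not divisible by the leading term of any quadratic binomial in $I_A$. Every quadratic move in $A'$ lifts to $A$, because $h$ is linear. So the image of the monomial is standard for $\prec'$. Moving one unit of $j$ between two factors cannot lower the weight, so the monomial uses the smallest available increments $c(a,i)$. These two properties determine it among the monomials of its multidegree. Hence it is standard. □

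4.2. *A characterization of rational models.* We can now state the main result.

THEOREM 4.1. *For an exponential model with positive weights, the following are equivalent:*

(a) *The model is a binomial tower.*

(b) *Its maximum likelihood estimate is a rational function.*

*In this case $A$ consists of all lattice points of $P$, the weights are determined by $P$ up to rescaling, and $I_A$ has a quadratic Gröbner basis.*

PROOF. Proposition 1 shows that (a) implies (b). Theorem 3.2 and induction on $d$ show that (b) implies (a). The remaining statements follow from (2.3) and Propositions 1 and 2. □

For graphical models, rationality is also equivalent to conditions on quadrics and to closedness of the image of the parametrization [12]. Those conditions do not imply rationality in general. The model with columns $(2,0),(1,1),(0,2)$ and unit weights is defined by one quadric and has closed image, but it is not a tower.

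Positivity of the weights is also needed. The polynomial $x^2+y^2+z^2-2(xy+xz+yz)$ has a birational mean map [13] and is not a tower under any complex rescaling. We do not classify such examples with complex weights, which do not define statistical models.

4.3. *Polytopes, unweighted models and linear precision.* Nakajima's theorem ([16]; see [5]) states that $\operatorname{Spec}\mathbf C[S]$, with $S$ as in the proof of Proposition 1, is a local complete intersection if and only if $P$ is lattice equivalent to a Nakajima polytope. Combined with Theorem 4.1, it gives an intrinsic criterion.

COROLLARY 1. *Let $P$ be a lattice polytope whose lattice points generate $M$. The following are equivalent:*

(a) *Some positive weights on the lattice points of $P$ give a rational MLE; that is, $P$ has rational linear precision.*

(b) *$P$ is lattice equivalent to a Nakajima polytope.*

(c) *$\operatorname{Spec}\mathbf C[S]$ is a local complete intersection.*

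The next corollary covers every matrix with distinct columns. In particular, it covers log-linear models for multiway tables with any pattern of structural zeros in which the sufficient statistics distinguish the cells.

COROLLARY 2. *A model with unit weights is rational if and only if, in suitable lattice coordinates, $A$ has the form (2.3) with every $h_k$ taking only the values $0$ and $1$.*

PROOF. Such a tower has unit weights. Conversely, suppose that $h_k(x)=n\ge2$ for some state $x$. The states $(x_1,\dots,x_{k-1},j,0,\dots,0)$ with $j=0,1,2$ have weights proportional to $1,n,\binom n2$. These numbers are not in geometric progression, so no rescaling makes them equal. □

REMARK 1. The graphical case follows quickly. Let the graphical model be rational, with at least two levels for each variable. The last extension supplies states $\xi,\xi'$ whose columns differ by the last basis vector. Every form that is nonnegative on $A$, and increases by $1$ from $\xi$ to $\xi'$, is at least $x_d$ on $A$.

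Choose a variable $v$ on which $\xi$ and $\xi'$ differ. Apply the last observation to the indicators of agreement with $\xi'$ on the cliques containing $v$. It follows that $x_d$ is supported on the states that agree with $\xi'$ on the union $U$ of these cliques. A nonzero function with such support has a nonzero interaction on all of $U$. So $U$ is a clique and $v$ is simplicial. Fixing the level of $v$ gives a face, whose model is rational by Lemma 2. By induction the graph is chordal.

Finally, let $\ell_i$ be the facet forms and put $\beta_a(b)=\prod_i\ell_i(b)^{\ell_i(a)}$. A model has *strict linear precision* if $\sum_aw_a\beta_a(b)(a-b)=0$ for all $b\in P$. Products of dilated unimodular simplices with multinomial weights have this property. Clarke and Cox [3] conjectured that no other polytopes occur.

COROLLARY 3. *The polytope of a model with strict linear precision is lattice equivalent to a product of dilated unimodular simplices.*

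PROOF. The hypothesis says that $\pi(\prod\ell_i(b)^{\ell_i})$ is proportional to $b$. So the model is rational, and every Horn form is a facet form or a multiple of $N$. We prove the conclusion for all such models by induction on $d$.

Let $L$ be the annihilator of a vertex. Then $\Lambda\cap L$ consists of facet forms, and there are exactly $d$ of them by Lemmas 2 and 3. Their sum is $1$ on the support of the link, and this support generates the lattice. Hence they form a lattice basis, and $P$ is smooth.

Lemma A.2 now gives $f=f'(t(1+s_1+\dots+s_q)^h)$ after rescaling, with $h\ge1$ on $A'$. If $f'$ has dimension zero we are done. Otherwise $h$ defines no facet of the polytope $P'$ of $f'$. By Lemma 3 the factor $h(b)^{-h}$ in (2.5) is not canceled, so $h$ is a multiple of $N$. Thus $P$ is the product of $P'$ and a dilated simplex, and $f'$ satisfies the induction hypothesis. □

## APPENDIX: PROOFS OF THEOREMS 3.1 AND 3.2

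We begin by disposing of Horn forms with exponent zero.

LEMMA A.1. *If a Horn form $\lambda$ has $e_\lambda=0$ and is not a multiple of $N$, then there is a critical hypersurface.*

PROOF. Let $L=\mathbf C\lambda$, and choose linear coordinates on $M_{\mathbf C}$ with first coordinate $\lambda$. Then $G=E_{11}/\lambda+R$, where $E_{11}$ is the matrix unit and $R$ is regular at the generic point of $\lambda=0$. Let $R'$ be $R$ without its first row and column. On $\lambda=0$ we have $R'=G^L$, and this matrix has corank $\kappa\ge1$ by Lemma 2. There $R$ has corank at least $\kappa-1$. So $\det G=\det R'/\lambda+\det R$ vanishes to order at least $\kappa-1$, and hence $\kappa=1$.

The image of $\Psi^L$ is therefore dense in an irreducible hypersurface of $T/T_L$. The preimage $Z\subset T$ of this hypersurface is preserved by $\lambda$. It is preserved by $N$ because $\Psi^L(\varepsilon b)=\varepsilon^N\Psi^L(b)$.

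Identify $\mathbf C(T)$ with $\mathbf C(b)$ by means of $\pi$. Let $\mathfrak m$ be the maximal ideal of the local ring of the hyperplane $\lambda=0$. The vector $D_\lambda b$ is the first column of $G^{-1}$. The cofactors in this column are regular, the first of them is $\det R'\in\mathfrak m$, and $\det G$ is a unit. Hence $D_\lambda$ preserves both the local ring and $\mathfrak m$.

Write $f=\sum f_k$ with $D_\lambda f_k=kf_k$. By Lemma 3 only $k\le0$ occurs. Since $D_\lambda f=\lambda(b)\in\mathfrak m$, we have $\sum k^jf_k\in\mathfrak m$ for all $j\ge1$. Thus $f_k\in\mathfrak m$ for $k<0$. If $\lambda(a)=k<0$, then $t^a$ has a pole along the hyperplane, so $f_k/t^a\in\mathfrak m$. This quotient is a Laurent polynomial on $T/T_L$, and so it vanishes on the image of $\Psi^L$. Therefore $D_\lambda f=\sum kf_k$ vanishes on $Z$. □

A nonzero face $F$ of $C$ is *smooth* if the image of $C$ modulo the span of $F$ is generated by a lattice basis. The polytope $P$ is *smooth* if all rays of $C$ are smooth.

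We use Wiemeler's theorem ([17]; see [18], Theorem 2.1): a simple polytope whose two-dimensional faces are all triangles or quadrilaterals is combinatorially a product of simplices. The triangular form in the next lemma is due to Dobrinskaya [7] and to Choi, Masuda and Suh [2].

LEMMA A.2. *Let $g$ be a rational model of positive dimension with smooth polytope, rescaled so that the constant $c$ in $\Psi$ is $1$. Suppose that every Horn form with exponent zero is a multiple of $N$. Then there are lattice coordinates, divided into blocks $x^{(1)},\dots,x^{(r)}$, in which the polytope is*

$$x^{(k)}_i\ge0,\qquad\sum_ix^{(k)}_i\le h_k\big(x^{(1)},\dots,x^{(k-1)}\big),$$

*where the $h_k$ are integer affine functions that are at least $1$ on the polytope.*

*Call a block* terminal *if no $h_j$ depends on it. Let $y_1,\dots,y_q$ be the coordinates of a terminal block, $E\subset M_{\mathbf C}$ its coordinate space and $h$ its bound, and put $y_0=h-\sum y_i$. Then $y_0,\dots,y_q$ are the only Horn forms that do not vanish on $E$, and*

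$$g=g'\big(t\,(1+s_1+\dots+s_q)^h\big)$$

*for a rational model $g'$.*

PROOF. By Lemma 3 and Wiemeler's theorem, the polytope is combinatorially a product of $r$ simplices. Take the facet forms at one vertex as coordinates $x^{(k)}_i$, grouped by factor. The remaining facet forms are $y_0^{(k)}=c_k-\sum_{j,i}B^k_{ji}x^{(j)}_i$.

Choose a set $J$ of blocks and an index $i(j)$ in each of them. The matrix $(B^k_{j,i(j)})_{j,k\in J}$ has determinant $\pm1$, by smoothness at the corresponding vertex. The sign is $+$ by induction on $|J|$, because the normal cones of adjacent vertices lie on opposite sides of their common wall. In particular $B^k_{ki}=1$.

Draw an arrow $j\to k$ when $j\ne k$ and some $B^k_{ji}\ne0$. A shortest directed cycle would give a determinant equal to $1$ plus a nonzero number. So there are no cycles, and the blocks can be ordered as stated. The function $h_k$ is the sum of the facet forms of the $k$th factor. These facets have no common point, so $h_k\ge1$.

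Now consider a terminal block, and let $K$ be the annihilator of $E$. This subspace is proper and contains $N$, so it is not facial. By Lemma 2, $e(K)\ge-(d-q)$. By (3.1), the exponents of the Horn forms outside $K$ therefore sum to at most $-(q+1)$. The facet forms outside $K$ are $y_0,\dots,y_q$, and they contribute exactly $-(q+1)$. Any further Horn form outside $K$ would have exponent zero, which is excluded.

It follows that the inverse mean map satisfies $s_i=y_i/y_0$. Equivalently, $D_{y_i}g=s_iD_{y_0}g$. Writing $g=\sum_at^ag_a(s)$, we get

$$\partial_ig_a=h(a)g_a-\sum_js_j\partial_jg_a\qquad\text{for all }i.$$

The derivatives $\partial_ig_a$ are thus all equal, and $(1+\sum s_j)\partial_ig_a=h(a)g_a$. So $g_a$ is a constant multiple of $(1+\sum s_j)^{h(a)}$. The model $g'$ is rational by (2.4). □

The next three lemmas share the following setting. Let $F\neq 0,C$ be a face with annihilator $L$, and put $\rho=\rho_L$. Assume that the link $g$ of $F$ satisfies the hypotheses of Lemma A.2. Choose a lattice complement of $M\cap L^\perp$ in $M$, and identify it with the lattice of $g$. For a terminal block of $g$, let $K\subset L$ be the subspace of forms vanishing on $E$. Then $K^\perp=L^\perp\oplus E$ and $h\in K$. The Horn forms of $f$ outside $K$ are $y_0,\dots,y_q$ and those outside $L$.

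LEMMA A.3. *If $G^K$ is degenerate, then $f$ has a critical hypersurface.*

PROOF. For $b_0\in L^\perp$ and $t\in T_L$, put

$$\Theta(b_0,t)=t\cdot\Xi_L\big(b_0+\pi_g(t)\big).$$

Generically this equals $\Psi(b_0+\pi_g(t))$. Hence $\pi(\Theta(b_0,t))=b_0+\pi_g(t)$ wherever $\Theta$ is defined in $T$.

Let $Z_g\subset T_L$ be the hypersurface $1+\sum s_i=0$, which is preserved by $\rho$. We have

$$\varepsilon^{-\rho}\,\Theta(b_0,\varepsilon^\rho t)=t\cdot\Xi_L\big(b_0+\varepsilon\pi_g(t)\big).$$

At $\varepsilon=0$ the right side is a local isomorphism in $(b_0,t)$ for generic $b_0$, because $G^L$ is nondegenerate. So $\Theta$ is a local isomorphism at some points of $L^\perp\times Z_g$. The closure $Z$ of $\Theta(L^\perp\times Z_g)$ is therefore an irreducible hypersurface. It is preserved by $N$, since $\Theta(\varepsilon b_0,\varepsilon^\rho t)=\varepsilon^N\Theta(b_0,t)$.

Because $h\ge1$ on the support of $g'$, at a point of $Z_g$ we have $\pi_g(t)=\gamma s\in E$ for some scalar $\gamma$. Hence $\pi(Z)\subseteq K^\perp$, and in particular $D_hf$ vanishes on $Z$.

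The image of $\Theta(b_0,t)$ in $T/T_K$ is the limit of $\Psi^K(b_0+\gamma's)$ as $\gamma'\to\gamma$. Indeed, at $b_0+\gamma's$ the forms $y_0,\dots,y_q$ contribute the coordinates $y_i/y_0=s_i$. Since $\Psi^K$ is not dominant, the image of $Z$ in $T/T_K$ is not dense. As $Z$ is an irreducible hypersurface, it must be invariant under $T_K$. Finally $N\notin L$, so $\dim W(Z)\ge2$. □

LEMMA A.4. *If $h\ne\rho$, then $G^K$ is degenerate.*

PROOF. The form $h\in K$ vanishes on $C$ only along $F$, whereas $K^\perp$ is larger than the span of $F$. So $K$ is not facial. By Lemma 2 it suffices to show that $G_K$ is nondegenerate.

Let $G'$ be the matrix $G$ of the model $g'$. By (2.5), $G_K=G'-h\otimes h/h(b)$. In terms of the parameters of $g'$,

$$\frac{\det G_K}{\det G'}=1-\frac{D_h^2g'}{D_hg'}=-\frac{\sum_aw'_at^a\,h(a)(h(a)-1)}{D_hg'}.$$

This is not identically zero, because $h\ne\rho$ means that $h(a)\ge2$ for some $a$. □

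LEMMA A.5. *Suppose that $g$ has two terminal blocks, both with bound $h=\rho$. Let $K$ and $K'$ be the corresponding subspaces. Then $G^K$ or $G^{K'}$ is degenerate.*

PROOF. By Lemma A.2 and (2.4), $g=(1+\sum s_i)(1+\sum s'_j)\,g''$ with $g''$ rational. Write $b=(b_0,y,y',z)$ accordingly, with $b_0\in L^\perp$. Put $z=h\beta$, where $h=\rho(z)$ and $\rho(\beta)=1$. We regard $y,y',\beta$ as column vectors in the space of $g$, padded with zeros. Differentiating the product gives

$$G_L^{-1}=V_0+\frac{yy'^{\mathsf T}+y'y^{\mathsf T}}h,$$

$$V_0=\operatorname{diag}(y+y')+(y+y')\beta^{\mathsf T}+\beta(y+y')^{\mathsf T}+hV''(\beta).$$

Here $V''$ is the inverse of the matrix $G$ of $g''$, which is homogeneous of degree one. Let $\mathcal O$ be the ring of holomorphic germs in $(b_0,y,y',h,\beta)$ at a point where $y,y',h$ vanish and $b_0,\beta$ are generic. The entries of $V_0$ lie in the maximal ideal of $\mathcal O$.

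The matrix $R=G-G_L$ is holomorphic in $b$ near this point. Its block $R_{00}$ on $L^\perp$ is invertible there, by Lemma 2. Let $H$ be the Schur complement of $R_{00}$ in $R$. Then

$$\det G=\det R_{00}\cdot\det G_L\cdot\det(I+G_L^{-1}H).$$

By Lemma 2, $\det G/\det G_L$ is a constant times $\prod_{\lambda\notin L}\lambda^{e_\lambda}$. So $\det(I+G_L^{-1}H)$ extends holomorphically in $b$ to our point. Its value there is $1$, because $G_L^{-1}$ is homogeneous of degree one in $(y,y',z)$.

The matrix $Q=H(I+V_0H)^{-1}$ is symmetric, with entries in $\mathcal O$. Put $Q_{11}=y^{\mathsf T}Qy$, $Q_{12}=y^{\mathsf T}Qy'$ and $Q_{22}=y'^{\mathsf T}Qy'$. The determinant formula for a perturbation of rank two gives

$$\det(I+G_L^{-1}H)=\det(I+V_0H)\cdot\frac{(h+Q_{12})^2-Q_{11}Q_{22}}{h^2}.$$

Hence the last fraction equals $v^2$ for some $v\in\mathcal O$ with value $1$. That is,

$$\big(Q_{12}+h(1+v)\big)\big(Q_{12}+h(1-v)\big)=Q_{11}Q_{22}.$$

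The first factor has linear part $2h$, so it is prime in $\mathcal O$. By symmetry we may assume that it divides $Q_{11}$. This factor vanishes where $h=0$ and $y'=0$, so $Q_{11}$ vanishes there too.

We now work on this locus, where $b=b_0+y$ ranges over an open subset of $K^\perp$. Take $y$ generic, and put $\xi=(I+V_0H)^{-1}y\neq0$ and $\eta=H\xi$. Then $y^{\mathsf T}\eta=Q_{11}=0$. From $y=\xi+V_0\eta$ we obtain

$$\xi=(1-\beta^{\mathsf T}\eta)\,y-\operatorname{diag}(y)\,\eta\in E.$$

The Schur complement of $R_{00}$ in $G^K$ is $\Gamma+H|_E$, where

$$\Gamma=\operatorname{diag}(1/y_i)+\mathbf 1\mathbf 1^{\mathsf T}/y_0,\qquad y_0=-\textstyle\sum_{i\ge1} y_i.$$

We have $\Gamma y=0$. Since $y^{\mathsf T}\eta=0$, we also have $\Gamma\operatorname{diag}(y)\eta=\eta|_E$. Therefore $(\Gamma+H|_E)\xi=0$, and $G^K$ is degenerate. □

THEOREM 3.1. *Every rational model of dimension $d\ge2$ has a critical hypersurface.*

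PROOF. By Lemma A.1 we may assume that every Horn form with exponent zero is a multiple of $N$.

Suppose first that $P$ is smooth. After rescaling, apply Lemma A.2 to the last block of $f$. If $q=1$, then $f$ vanishes on the hypersurface $1+s_1=0$. Its stabilizer has dimension $d\ge2$ and contains $N$, so it is critical. If $q\ge2$, then $s_1+s_2=0$ is critical, because $D_{y_1+y_2}f=(s_1+s_2)\,\partial f/\partial s_1$.

Otherwise let $F$ be maximal among the nonzero faces that are not smooth, and let $L$ be its annihilator. The link $g$ of $F$ has positive dimension. Its polytope is smooth by the maximality of $F$, and it is not a unimodular simplex. Since $N\notin L$, no Horn form of $g$ has exponent zero. So Lemma A.2 applies to $g$.

If some terminal block has $h\ne\rho$, then Lemmas A.4 and A.3 finish the proof. If none does, then $h_r$ is the constant $1$. It follows that $r\ge2$, since the polytope is not a unimodular simplex, and that block $r-1$ is terminal as well. Now Lemmas A.5 and A.3 finish the proof. □

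For the second theorem, let $Z$ be a critical hypersurface and put $W=W(Z)$. Choose coordinates $t=(u,s)$, where $u\in T_W$ and $s=(s_1,\dots,s_m)$ are coordinates on $T/T_W$. Write $\pi=(z,y)$ accordingly. Then $Z$ is defined by an irreducible Laurent polynomial $\varphi(s)$. Put $\mathbf k=\mathbf C(z)$, so that $\mathbf C(T)=\mathbf k(y)$ by rationality.

LEMMA A.6. *We have $\mathbf C(T)=\mathbf k(s)$. Under this identification, the valuation $\operatorname{ord}_\varphi$ on $\mathbf k(s)$ is the valuation $-\deg$ on $\mathbf k(y)$.*

PROOF. Put $\varphi_i=s_i\partial_i\varphi$. We first recall the standard fact that the Gauss map $(\varphi_1:\dots:\varphi_m)$ of the hypersurface $\varphi=0$ in $T/T_W$ is dominant. If it were not, the fiber over a general point $\eta$ of its image would contain a curve, and $\sum\eta_i\,d\log s_i$ would vanish on that curve. A residue at infinity gives a nonzero integer vector orthogonal to $\eta$. There are only countably many such vectors, so one of them is orthogonal to the whole image. Its one-parameter subgroup then preserves $\varphi=0$, contrary to the definition of $W$.

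The functions $z$ and $s$ are algebraically independent, because $V$ is positive definite on $T_{>0}$. Hence $\mathbf C(T)$ is a finite extension of $\mathbf k(s)$. Let $v$ be any extension of $\operatorname{ord}_\varphi$ to $\mathbf C(T)$, normalized to have value group $\mathbf Z$, and put $p=v(\varphi)$. This valuation is trivial on $\mathbf k$, and $v(s_i)=0$.

The numbers $v(u_j)$ are not all zero. Otherwise $v$ would be nonnegative on Laurent polynomials, and so $v(D_\theta f)>0$ for the form $\theta$ that makes $Z$ critical. But $D_\theta f=\theta(z)$ is a nonzero element of $\mathbf k$. Thus $\omega=\sum_jv(u_j)z_j$ is a nonzero element of $\mathbf k$.

Consider the $\mathbf k$-derivations

$$\delta_1=\frac\varphi{\varphi_1}s_1\partial_1,\qquad\delta_i=s_i\partial_i-\frac{\varphi_i}{\varphi_1}s_1\partial_1\quad(i\ge2).$$

They are dual to $d\log\varphi,\ d\log s_2,\dots,d\log s_m$, and they extend uniquely to $\mathbf C(T)$. The completion at $v$ is a field of Laurent series in a $p$th root of a constant multiple of $\varphi$, with coefficients algebraic over $\mathbf k(s_2,\dots,s_m)$. Hence, for nonzero $x\in\mathbf C(T)$, every $\delta_ix/x$ has nonnegative valuation, and $\delta_1x/x$ has residue $v(x)/p$.

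Since $N\in W$, we have $f=N(z)\in\mathbf k$. So each of these derivations $\delta$ satisfies

$$0=\delta f=\sum_jz_j\frac{\delta u_j}{u_j}+\sum_iy_i\frac{\delta s_i}{s_i}.$$

Taking $\delta=\delta_1$ shows that $y_1\varphi/\varphi_1$ has residue $-\omega/p\ne0$, so $v(y_1)=-p$. Taking $\delta=\delta_i$ shows that $v(y_i-y_1\varphi_i/\varphi_1)\ge0$. Thus $y_i/y_1$ has the same residue as $\varphi_i/\varphi_1$. These $m-1$ residues are algebraically independent over $\mathbf k$, because the Gauss map is dominant.

It follows that $v=-p\deg$ on $\mathbf k[y]$, and so $p=1$. The extension $v$ is therefore unique and unramified. Its residue field is generated over $\mathbf k$ by the $\varphi_i/\varphi_1$, so the residue degree is one. The fundamental equality for discrete valuations in a finite separable extension now gives $[\mathbf C(T):\mathbf k(s)]=1$. □

THEOREM 3.2. *Every rational model of dimension $d\ge1$ is equivalent to a binomial extension of a rational model.*

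PROOF. If $d=1$, write $f=t_0\varphi(s)$. The degree of $s\varphi'/\varphi$ is the number of distinct nonzero roots of $\varphi$. So $\varphi$ is a monomial times a power of $1+cs$, and $c>0$ because the coefficients are positive.

Let $d\ge2$. By Theorem 3.1 we can choose a critical hypersurface $Z$ with $\dim W(Z)$ as large as possible. We keep the notation of Lemma A.6 and write $f=\sum_xf_x(s)u^x$.

By that lemma, $f$ has a birational mean map when regarded as a Laurent polynomial in $u$ over $\mathbf C(s)$. By Lemma 1, $u=\gamma(s)^{-1}\Psi_1(z)$, where $\gamma$ is a rational map to $T_W$ and $\Psi_1$ has constant coefficients. Thus

$$N(z)=\sum_xf_x(s)\gamma(s)^{-x}\,\Psi_1(z)^x.$$

The functions $\Psi_1^x$ are linearly independent over $\mathbf C(s)$, as the $u^x$ are. Differentiating in $s$ with $z$ fixed shows that each $f_x\gamma^{-x}$ is constant. So $f=f'(u\gamma(s))$ for a Laurent polynomial $f'$ with constant coefficients.

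Up to constants and monomials, write $\gamma=\prod_j\psi_j^{h_j}$. Here the $\psi_j$ are distinct irreducible Laurent polynomials, and the $h_j\in W$ are nonzero integral forms. Each $h_j$ is nonnegative on the support of $f'$, because the $f_x$ are Laurent polynomials. Consequently $\psi_j$ divides $D_{h_j}f$.

The hypersurface $\psi_j=0$ is therefore critical, and its stabilizer contains $W$. By maximality the stabilizer equals $W$. Lemma A.6 then gives $\operatorname{ord}_{\psi_j}=-\deg=\operatorname{ord}_\varphi$, so $\psi_j$ is a unit times $\varphi$. After a change of lattice coordinates that absorbs the monomial part of $\gamma$, we have

$$f=f'\big(u\,\varphi(s)^h\big).$$

Here $h\ne0$, since $A$ generates $M$. Choose $x$ in the support of $f'$ with $n=h(x)\ge1$. Then $\varphi(1)\neq0$, because $f_x(1)>0$, and we normalize $\varphi(1)=1$. Now $f'$ and $\varphi^n$ have positive coefficients. By (2.4), both $f'$ and $t_0\varphi^n$ are rational models.

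Suppose that $m\ge2$. By Theorem 3.1, the model $t_0\varphi^n$ has a critical hypersurface $\psi(s)=0$, with associated form $(\theta_0,\theta')$. The hypersurface $\psi=0$ is preserved by a one-parameter subgroup of $T/T_W$, so it differs from $\varphi=0$. Hence $\theta_0\varphi+nD_{\theta'}\varphi$ vanishes on it, and $\theta'\ne0$. The form $\theta=(\theta_0h,\,n\theta')$ satisfies

$$D_\theta f=D_hf\cdot\frac{\theta_0\varphi+nD_{\theta'}\varphi}{\varphi}.$$

So $\psi=0$ defines a critical hypersurface for $f$ whose stabilizer contains both $W$ and $\theta\notin W$. This contradicts the choice of $Z$.

Therefore $m=1$, and $\varphi$ is a monomial times $1+cs$. We have $c>0$ because $\varphi^n$ has positive coefficients. Absorbing the monomial and rescaling $s$ gives $f=f'(u(1+s)^h)$. □
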